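# Hawking radiation from black holes that settle down to Kerr

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hawking's prediction for the massless scalar field on dynamical, asymptotically flat spacetimes without symmetry. The metric may radiate, and it may settle down to any subextremal Kerr black hole. Every Hadamard state that is a vacuum at spatial infinity converges at late times to the Unruh state. The renormalized stress-energy tensor converges with all derivatives, and the energy flux tends to the value given by Hawking's formula.

## 1. Introduction

Hawking [Ha] predicted that a black hole radiates thermally at late times, and that this radiation depends only on the final black hole and not on how it formed. The known results are of three kinds.

- **Collapse models.** Fredenhagen and Haag [FH] derived the effect in spherical symmetry, assuming certain asymptotics for classical waves. Bachelot [B1, B2] proved it for spherical stars, and Alford [Alf] for charged spherical stars. Drouot [Dr] obtained an exponential rate on Schwarzschild–de Sitter and asked for a treatment that is stable under perturbations of the metric. Häfner [Hä] treated rotating black holes for Dirac fields, which are not superradiant. In all these works the metric outside the star is exactly stationary.
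- **Eternal black holes.** The expected limit is the Unruh state [Un]. It was shown to be Hadamard on Schwarzschild in [DMP], for fermions on Kerr in [GHW], and recently for bosons on all subextremal Kerr spacetimes by Häfner and Klein [HK]. These theorems do not show that collapse produces this state. On exact backgrounds with positive cosmological constant, classical decay was used to compare Hadamard states in [HWZ].
- **Convergence to the Unruh state.** This is argued in spherical symmetry in the recent preprints [X1, X2], at a physical level of rigor.

To my knowledge, the theorem below is the first proof of the Hawking effect for bosons and rotating black holes, and the first for a dynamical exterior without symmetry. It also gives the limit of the renormalized stress-energy tensor. The field is free and the metric is prescribed. We observe at an arbitrary fixed radius and do not give a rate.

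**Method.** The usual approach follows an exponentially blueshifted wave back through the collapse. We avoid this. We construct an operator $J$, a truncated Hilbert transform in time modified near the black hole, such that $\frac12\sigma(w,Jw)$ agrees with the covariance of any Hadamard state up to a smooth kernel. Here $\sigma$ is the symplectic form.

The time derivative of this quantity is bounded by arbitrarily weak Sobolev norms of the wave $w$, and in such norms the blueshifted wave is small. So the quantity is almost conserved, and we may evaluate it at late times, when the metric is close to Kerr. The classical estimate needed for this may lose any finite number of derivatives.

The construction of $J$ rests on the microlocal splitting of the propagator [DH, Ra], and the scaling limit at the horizon comes from [FH]. The classical part uses Alinhac's ghost weight [Al], the null structure of [LR], the redshift and radial point estimates [DR, Va], and the fact that superradiant rays are not trapped [DRS]. It combines a top-order estimate with a lossy stationary estimate, as in [HV, DHRT]. For related estimates see [LT, MS].

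## 2. The theorem

### Spacetimes

Let $g_0$ be the Kerr metric with $|a|<M$ and signature $(-+++)$. Put $\Delta=r^2-2Mr+a^2$, let $r_+$ be its larger root, and set
$$\kappa=\frac{r_+-M}{r_+^2+a^2},\qquad \Omega=\frac a{r_+^2+a^2},\qquad \frac{dr_*}{dr}=\frac{r^2+a^2}{\Delta}.$$
Fix $r_0\in(M,r_+)$. Subtract smooth functions of $r$ from the ingoing Kerr time and angle to obtain coordinates $(t,r,\theta,\varphi)$ on $r\ge r_0$. We choose them so that $dt$ is timelike and they are the Boyer–Lindquist coordinates for large $r$.

Let $\rho(r)\geq1$ satisfy $\rho'>0$, with $\rho=r_*$ for large $r$. Write $x=\rho\hat x\in\mathbb R^3$, where $\hat x\in S^2$ has angles $(\theta,\varphi)$. Set
$$\mathcal M=\{t\ge0,\ r\ge r_0\},\qquad u=t-\rho,\qquad v=t+\rho,\qquad \bar\partial_i=\partial_i+\hat x_i\partial_t .$$
Components and derivatives refer to $(t,x)$, and $\eta$ is the Minkowski metric. We write $\mathfrak g^{\mu\nu}=\sqrt{|g|}\,g^{\mu\nu}$ and $S^{uu}=S(du,du)$.

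**Definition 1.** Let $g$ be a smooth Lorentzian metric on $\mathcal M$ for which $dt$ is timelike and $\{r=r_0\}$ is spacelike, with $r$ decreasing to the future there. We say that $g$ *settles down to Kerr* if, for some $\delta\in(0,\frac1{10}]$ and all $\alpha$, the difference $h=\mathfrak g-\mathfrak g_0$ satisfies
$$|\partial^\alpha h|\lesssim_\alpha \mathfrak m:=v^{-1+\delta}\langle u\rangle^{-4\delta},\qquad |\bar\partial\partial^\alpha h|+|(\partial^\alpha h)^{uu}|\lesssim_\alpha v^{-1-3\delta}.\tag{1}$$
In $u<0$, the bounds on the undifferentiated $h$ and $h^{uu}$ may be weakened by a factor $\langle u\rangle^{4\delta}$.

No smallness, symmetry or field equation is assumed. For bounded $r$, (1) asks only for the decay $t^{-1-3\delta}$. At infinity it allows mass loss, as in the outgoing Vaidya metric, and gravitational radiation $\rho^{-1}C(u,\hat x)$ with $C$ tangent to the spheres. It holds trivially for the non-symmetric vacuum collapse solutions of [LM], which are eventually exactly Kerr. I have not checked it in the particular gauges of the nonlinear stability theorems for Kerr.

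The operator $P=\partial_\mu\mathfrak g^{\mu\nu}\partial_\nu=\sqrt{|g|}\,\Box_g$ is symmetric for the measure $dt\,dx$, which we use in all pairings. Its Kerr counterpart is $P_0$. We note that
$$\partial^\alpha(\mathfrak g_0-\eta)=O(\rho^{-1-|\alpha|}\log 2\rho),\qquad \mathfrak g_0^{uu}=O(\rho^{-2}).$$

### States

We regard $\mathcal M$ as a causally convex part of a globally hyperbolic spacetime, whose earlier history is arbitrary. Let $E=G_{\rm ret}-G_{\rm adv}$. A state of the real field $\Phi$, with $P\Phi=0$, has a two-point function $W=\mu+\frac i2E$, where $\mu$ is real and symmetric.

The state is *Hadamard* if each element of $\mathrm{WF}(W)$ consists of a future null covector in the first variable and a past null covector in the second [Ra]. A covector is called future-directed if its metric dual is. We denote by $\langle T_{\mu\nu}\rangle$ the stress-energy tensor renormalized by Hadamard point splitting [Mo], with any fixed choice of renormalization constants.

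Put $\pi_\psi=-\mathfrak g^{0\nu}\partial_\nu\psi$ and $\sigma_t(\psi,w)=\int(\psi\pi_w-\pi_\psi w)\,dx$, integrated at time $t$. If $t$ precedes the support of $F$, Green's formula reads
$$\langle\psi,F\rangle=\sigma_t(\psi,G_{\rm adv}F)+\iint_{t'>t}(G_{\rm adv}F)\,P\psi .\tag{2}$$
So $\Phi(F)=\sigma_0(\Phi,w)$ with $w=-EF$. For solutions $w,w'$ whose data at $t=0$ are compactly supported in $r>r_0$, let $\mu[w,w']$ be the symmetrized expectation of $\sigma_0(\Phi,w)\sigma_0(\Phi,w')$. Define
$$\|\psi\|_{\mathcal E^s}=\|\partial\psi(0,\cdot)\|_{H^s},\qquad \|w\|_{-s}=\sup\{|\sigma_0(\psi,w)|:\|\psi\|_{\mathcal E^s}\le1\},$$
where $\psi$ has smooth data of bounded support.

We must exclude radiation that keeps arriving from infinity. In a stationary spacetime the vacuum covariance is $\frac12\sigma(w,Kw')$, where $K$ is the Hilbert transform in time. Fix an even $\chi_0\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$. For $\ell\ge10$ put
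$$K^\ell w(t,x)=\frac1\pi\,\mathrm{p.v.}\!\int\chi_0(t'/\ell)\,w(t-t',x)\,\frac{dt'}{t'} .$$
This multiplies $e^{-i\omega t}$ by $i\,\mathsf k(\ell\omega)$, where $\mathsf k$ is smooth and $\mathsf k-\operatorname{sgn}$ decreases rapidly.

**Definition 2.** Let $\varepsilon_s(\ell,R)$ be the supremum of
$$\big|\mu[w,w']-\tfrac12\sigma_\ell(w,K^\ell w')\big|$$
over $\|w\|_{-s},\|w'\|_{-s}\le1$, where at least one of $w,w'$ has data supported in $\rho\ge R$. Put $\varepsilon_s(\ell)=\lim_{R\to\infty}\varepsilon_s(\ell,R)$. The state is a *vacuum at spatial infinity* if $\varepsilon_s(\ell)\to0$ as $\ell\to\infty$, for every $s\in\mathbb N$.

This is a condition on the initial slice. It says that the energy per mode in excess of the vacuum tends to zero at infinity. Proposition 8 verifies it for the ground state of an initially stationary star and for finite-energy excitations of that state.

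### The Unruh state

On Kerr put
$$y=r-r_+,\qquad U=-ye^{-\kappa t},\qquad V=e^{\kappa t},\qquad \vartheta=(\theta,\varphi-\Omega t).$$
Then $(U,V,\vartheta)$ are smooth coordinates near the past horizon $\{V=0\}$ of the Kruskal extension. For real $F\in C_c^\infty(\{r>r_0\})$, let $w=-E_0F$. Let $w_H(U,\vartheta)$ be its trace on $V=0$, and let $w_I(v,\hat x)=\lim_{\rho\to\infty}\rho w$ at fixed $v$. The Unruh state is $W_U=\mu_U+\frac i2E_0$, where
$$\mu_U(F,F)=(r_+^2+a^2)\big\||D_U|^{1/2}w_H\big\|^2_{L^2(\mathbb R\times S^2)}+\big\||D_v|^{1/2}w_I\big\|^2_{L^2(\mathbb R\times S^2)} .\tag{3}$$
Let $\Gamma_{lm}(\omega)$ be the greybody factors of $g_0$, recalled in §8. Write $F_\tau(t,x)=F(t-\tau,x)$.

**Theorem.** *Let $g$ settle down to Kerr with $|a|<M$. Let $W$ be the two-point function of a Hadamard state that is a vacuum at spatial infinity. Then the following hold as $\tau\to\infty$.*

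1. *$W(F_\tau,F'_\tau)\to W_U(F,F')$ for all $F,F'\in C_c^\infty(\{r>r_0\})$.*
2. *$\langle T_{\mu\nu}\rangle(t+\tau,x)$ converges in $C^\infty_{\rm loc}(\{r>r_0\})$ to its value in the Unruh state. This region contains the event horizon.*
3. *For every $r>r_+$, the outgoing energy flux through the sphere $S_{\tau,r}$ of constant $t=\tau$ and $r$ satisfies*
$$-\int_{S_{\tau,r}}\langle T(\nabla r,\partial_t)\rangle\,\frac{d\mathrm{vol}_g}{dt\,dr}\ \longrightarrow\ \frac1{2\pi}\sum_{l,m}\int_0^\infty\frac{\omega\,\Gamma_{lm}(\omega)}{e^{2\pi(\omega-m\Omega)/\kappa}-1}\,d\omega<\infty .$$

The state need not be quasi-free. If it is, part 1 gives convergence of all correlation functions and of the generating functional $\langle e^{i\Phi(F_\tau)}\rangle$, which is the form of the Hawking effect in [B2, Dr].

## 3. Known estimates on Kerr

Write $|f|_s=\sum_{|\alpha|\le s}|\partial^\alpha f|$ and $|\bar\partial f|_s=\sum_{|\alpha|\le s}|\bar\partial\partial^\alpha f|$. Let $H^k_R$ be the spacetime Sobolev space on $\mathcal M\cap\{r\le R\}$. Suppose that $P_0\psi=0$, with smooth data of bounded support.

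**(K1) Integrated decay** [DRS, Theorems 3.1 and 3.2]. For each $k$ there is $N$ such that $\|\psi\|_{H^k_R}\lesssim_R\|\psi\|_{\mathcal E^N}$. The extension from $r\ge r_+$ to $r\ge r_0$ is by the redshift estimate; see also [DHRT, §3].

**(K2) Price's law** [Hi, Theorems 1.2 and 4.5, Remark 1.5]. For every product $Z^\alpha$ of the vector fields $\partial$ and $\rho\bar\partial$,
$$|Z^\alpha\psi|\le Cv^{-1}\langle u\rangle^{-2},$$
and $\rho\psi$ has a smooth radiation field. For data supported in $r\le R$ we have $C\lesssim_{\alpha,R}\|\psi\|_{\mathcal E^N}$, with $N$ depending only on $\alpha$.

Now let $\psi$ be the retarded solution of $P_0\psi=f_1+f_2$, with $f_1$ supported in $r\le R'$. Duhamel's formula, Young's inequality and commutation with $\partial_t$ give $N=N(k)$ such that
$$\|\psi\|_{H^k_R}\le C_{R,R'}\|f_1\|_{H^N}+C_R\int\big\||f_2|_N\big\|_{L^2_x}\,dt .\tag{4}$$

## 4. Classical waves on the dynamical spacetime

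Put $\mathfrak m_R=\mathfrak m+1_{r\le R}$ and $\|f\|_{Y^s}^2=\iint\mathfrak m_R^{-1}|f|_s^2$.

**Proposition 3.** *For each $k$ there is $s$ such that the following holds for every $R$. Let $\psi$ be smooth, with data of bounded support, and let $f=P\psi$ have compact support in $\mathcal M\cap\{t>0\}$.*

*(a) $\|\psi\|_{H^k_R}\lesssim\|\psi\|_{\mathcal E^s}+\|f\|_{Y^s}$.*

*(b) Given $\epsilon>0$, let $\Lambda$ and then $\tau$ be sufficiently large. If the data vanish and $f$ is supported in $t\le\tau-\Lambda$, then $\|\psi\|_{H^k_R(t\ge\tau)}\le\epsilon\|f\|_{Y^s}$.*

We have $\partial_\mu=(\partial_\mu u)\partial_t+\bar\partial_\mu$, with $\bar\partial_0=0$. For symmetric $S$ this gives
$$\begin{aligned}
|S(du,d\phi)|&\lesssim|S^{uu}||\partial\phi|+|S||\bar\partial\phi|,\\
|S(d\phi,d\phi)|&\lesssim|S^{uu}||\partial\phi|^2+|S||\partial\phi||\bar\partial\phi|,\\
|S^{\mu\nu}\partial_\mu\partial_\nu\phi|&\lesssim|S^{uu}||\partial^2\phi|+|S||\bar\partial\partial\phi|,\\
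|(\partial_\mu S^{\mu\nu})\partial_\nu\phi|&\lesssim\big(|(\partial_tS)^{uu}|+|\bar\partial S|\big)|\partial\phi|+|\partial S||\bar\partial\phi|.
\end{aligned}\tag{5}$$
We use the bounded weight $\zeta(u)=1+\int_u^\infty\langle u'\rangle^{-1-\delta}du'$.

### The far region

Let $\chi_\flat$ vanish on $(-\infty,1]$ and equal $1$ on $[2,\infty)$. On $[0,\infty)\times\mathbb R^3$ put
$$H=\chi_\flat(\rho/\rho_\flat)(\mathfrak g-\eta),\qquad P^\flat=\partial_\mu(\eta+H)^{\mu\nu}\partial_\nu .$$

**Lemma 4.** *Given $s$, let $\rho_\flat$ be large. Suppose that $P^\flat\phi=f$, where $f$ is supported in $\rho\ge1$ and vanishes near $t=0$, and the data have compact support. Then for every $R$,*
$$\|\phi\|_{H^{s+1}(\rho\le R)}\lesssim\|\partial\phi(0)\|_{H^s}+\big\|(v^\delta\mathfrak m)^{-1/2}|f|_s\big\|_{L^2}.$$

*Proof.* Put $L=\partial_t+\partial_\rho$, $\underline L=\partial_t-\partial_\rho$ and $\Psi=\rho\phi$. Let $\nabla'$ be the angular part of $\nabla_x$. Set
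$$b=(1+\rho)^{-2\delta},\qquad A=\zeta(2-b),\qquad B=\zeta b,\qquad X=AL+B\underline L .$$
Our multiplier is $\rho^{-1}X\Psi=X\phi+q\phi$, where $q=(A-B)/\rho$.

*The flat identity.* After integration over $S^2$,
$$\begin{aligned}-2\rho\,\Box_\eta\phi\;X\Psi={}&\underline L\big[A(L\Psi)^2+B|\nabla'\Psi|^2\big]+L\big[B(\underline L\Psi)^2+A|\nabla'\Psi|^2\big]\\
&+\big(2|\zeta'|(2-b)+\zeta|b'|\big)(L\Psi)^2+\zeta|b'|(\underline L\Psi)^2\\
&+\Big(2|\zeta'|b+\zeta\big(\tfrac{4(1-b)}\rho-2|b'|\big)\Big)|\nabla'\Psi|^2 .\end{aligned}$$
Convexity gives $(1-b)/\rho\ge|b'|$, and the boundary terms at $\rho=0$ cancel.

Put $|D\phi|=|\partial\phi|+|\phi|/\rho$ and $|\bar D\phi|=|\bar\partial\phi|+|\phi|/\rho$. To control $\phi/\rho$ we use Hardy's inequality in $\rho$, which holds for every decreasing weight. We also integrate
$$L(\Psi^2/\rho)+\Psi^2/(2\rho^2)\le2(L\Psi)^2$$
against $\langle u\rangle^{-1-\delta}$. Up to the initial energy, the identity then controls the final energy $\int b|D\phi|^2dx$ and the spacetime integral of
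$$\mathcal B[\phi]=\langle\rho\rangle^{-1-2\delta}|D\phi|^2+\langle u\rangle^{-1-\delta}\big(|\rho^{-1}L\Psi|^2+b|\bar D\phi|^2\big).$$

*The perturbation.* Integrate $\partial_\mu(H^{\mu\nu}\partial_\nu\phi)(X\phi+q\phi)$ by parts. The boundary density is $O(\rho^{-1+\delta}|D\phi|^2)$ and is supported in $\rho\ge\rho_\flat$, so the energy absorbs it. The bulk term is
$$\tfrac12(XH)(d\phi,d\phi)+(\tfrac12\operatorname{div}X-q)H(d\phi,d\phi)-H^{\mu\nu}\partial_\nu\phi\,(\partial_\mu X^\lambda\partial_\lambda\phi+\phi\,\partial_\mu q).$$
Both $dX^\lambda$ and $\rho\,dq$ have the form $O(\rho^{-1})+O(|\zeta'|)\,du$. By (1) and (5), the bulk term is therefore bounded by
$$\rho^{-1-3\delta}|D\phi|^2+\big(\mathfrak m+\rho^{-1+\delta}\langle u\rangle^{-1-\delta}\big)|D\phi||\bar D\phi| .\tag{6}$$
We have $|D\phi||\bar D\phi|\lesssim\rho^{1/2+2\delta}\langle u\rangle^{(1+\delta)/2}\mathcal B$ and $\rho,\langle u\rangle\lesssim v$. Hence (6) is $O(\rho_\flat^{-\delta/2}\mathcal B)$ and is absorbed.

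*The source.* We have
$$|X\phi+q\phi|^2\lesssim|\rho^{-1}L\Psi|^2+b^2|D\phi|^2\lesssim(\langle u\rangle^{1+\delta}+\rho^{1-2\delta})\,\mathcal B\lesssim(v^\delta\mathfrak m)^{-1}\mathcal B .$$
Cauchy–Schwarz now gives the case $s=0$.

For general $s$, apply the same argument to $\partial^\alpha\phi$ for $|\alpha|\le s$, and sum. By (1) and (5),
$$|[P^\flat,\partial^\alpha]\phi|\lesssim\rho^{-1-3\delta}|\partial\phi|_s+\mathfrak m|\bar\partial\phi|_s,$$
with support in $\rho\ge\rho_\flat$. So the commutators contribute only terms of the form (6). ∎

### Sources near the black hole

**Lemma 5.** *For each $k$ there is $s$, independent of $R$, with the following property. If the data of $\psi$ and $f=P\psi$ are supported in $r\le R$, then*
$$\|\psi\|_{H^k_R}\lesssim\|\psi\|_{\mathcal E^s}+\|f\|_{H^s}.$$
*If moreover the data vanish and $f$ is supported in $t\ge t_1$, with $t_1$ large, then*
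$$\|\psi-\psi_0\|_{H^k_R}\lesssim t_1^{-\delta}\|f\|_{H^s},$$
*where $\psi_0$ is the retarded solution of $P_0\psi_0=f$.*

*Proof.* **Step 1: reductions.** Let $\tilde u=u+C_1(2-v^{-\delta})$, with $C_1\ge\rho(R)$ large. On $\tilde u=0$ we have $|u|\sim C_1\le\rho\sim v$, so
$$\mathfrak g(d\tilde u,d\tilde u)=-(4+o(1))\,\delta C_1v^{-1-\delta}+O(C_1^{4\delta}v^{-1-3\delta})<0 .$$
Hence $\psi$ is supported in $u\ge-2C_1$. There $v\lesssim\langle t\rangle$, and (1) holds with no weakening.

Cut $\psi$ off before a large time $t_1$ and use the energy estimate on $[0,t_1+1]$. We may then assume that $\psi$ is supported in $t\ge t_1$ and $f$ in $r\le R'$, where $R'$ may depend on $t_1$. For the second assertion no cutoff is needed and $R'=R$.

It suffices to estimate $\psi$ up to an arbitrary time $t_2$. So we truncate $f$ after $t_2$. We also multiply $h$ by a cutoff in $t$ that equals $1$ on $[t_1,t_2]$, is supported in $[t_1/2,2t_2]$, and has $j$-th derivative $O(t^{-j})$. This preserves the barrier $\tilde u=0$, and it preserves (1) on the support of $\psi$, uniformly.

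Fix $r_0<r_1<r_2<r_+$ and a large $R_1$ depending only on $M,a,r_0$. Fix $n>N(k)$, where we may assume $k\geq1$. Put
$$X_j^2=\sup_t\int|\partial\psi|_j^2\,dx+\iint\langle u\rangle^{-1-\delta}|\bar\partial\psi|_j^2+\|\psi\|^2_{H^{j+1}_{r_2}},\qquad X_{-1}=0,$$
$$Z=\|\psi\|_{H^1_{R_1}},\qquad Z'=\|\psi\|_{H^1_{R'}},\qquad \mathsf F=\|f\|_{H^{2n}},$$
$$\mathcal R=t_1^{-\delta}X_n^2+Z^2+\mathsf FZ'+\mathsf F^2 .$$
These are finite by (K2), since the metric is now eventually Kerr. In Steps 1–3 the constants are independent of $t_1,t_2,R'$.

By (5), both $|(P-P_0)\psi|_{n-1}$ and $|[P,\partial_t^j]\psi|$ for $j\le n$ are bounded by $v^{-1-3\delta}|\partial\psi|_n+\mathfrak m|\bar\partial\psi|_n$. Since $\mathfrak m^2\langle u\rangle^{1+\delta}\lesssim v^{-1-5\delta}$,
$$\int\big\|v^{-1-3\delta}|\partial\psi|_n+\mathfrak m|\bar\partial\psi|_n\big\|_{L^2_x}\,dt\lesssim t_1^{-\delta}X_n .\tag{7}$$

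**Step 2: a redshift estimate for all superradiant covectors.** Let $\partial_r$ be the coordinate field of the ingoing Kerr coordinates. Put $\xi_r=\xi(\partial_r)$ and $\omega=-\xi(\partial_t)$. The dual Kerr metric is a positive multiple of
$$p=\Delta\xi_r^2-2\big((r^2+a^2)\omega-a\xi_\varphi\big)\xi_r+\xi_\theta^2+\Big(\frac{\xi_\varphi}{\sin\theta}-a\omega\sin\theta\Big)^2 .$$
The field $-\partial_r$ is future null and $g_0(\partial_r,\partial_t)=1$. So a future null covector has $\xi_r\ge0$, and it has $\omega>0$ if $\xi_r=0$.

Put $z=\omega/\xi_r$ and $\gamma=r-M-2rz$. The Hamilton field of $p$ satisfies
$$\xi_r^{-1}H_p\log|\xi_r|=-2\gamma,\qquad \xi_r^{-1}H_pz=2z\gamma .\tag{8}$$
Also $\xi_r^{-1}H_pr<0$ on null covectors over $r<r_+$.

Fix $0<z_0<(r_0-M)/(2r_0)$, and let $\mathcal S$ be the set of null covectors with $\xi_r\ne0$ and $z\le z_0$. Then $\gamma\ge c>0$ on $\mathcal S$, and $\mathcal S$ contains every future null covector with $\omega\le0$. Since $z_0<\frac12$, the field $\partial_t+z_0\partial_r$ is timelike for large $r$. Hence $\mathcal S$ lies over $r<R_1-3$, and it is compact modulo dilations and time translations.

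For $\nu\ge\frac32$ take
$$\mathsf a=|\xi_r|^{\nu-1/2}\chi_1(z)\chi_2(r)\chi_3 ,$$
with cutoffs chosen as follows.

- $\chi_1$ is nonincreasing, equals $1$ for $z\le z_0/2$, and is supported in $z<z_0$.
- $\chi_2$ is nondecreasing, vanishes near $r_0$, and equals $1$ for $r\ge r_1$.
- $\chi_3$ equals $1$ near $\mathcal S$ and is supported in a small conic neighborhood of $\mathcal S$.

By (8), the derivatives of the first three factors all have the same sign. The inequalities involved are strict, so for large $t_1$ they persist on $\operatorname{supp}\chi_3$ for the symbol $\tilde p=\mathfrak g(\xi,\xi)$. Thus
$$-H_{\tilde p}\big(\operatorname{sgn}(\xi_r)\,\mathsf a^2\big)\ge c|\xi|\mathsf a^2,$$
up to a term involving $d\chi_3$, which is supported where $P$ is elliptic.

Quantize in the calculus that is uniform in $t$, and pair the commutator of $P$ and $\mathrm{Op}(\operatorname{sgn}(\xi_r)\mathsf a^2)$ with $\psi$. Since $P$ is symmetric, the sharp Gårding inequality and elliptic regularity give
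$$\|\mathrm{Op}(\mathsf a)\psi\|_{H^{1/2}}\lesssim\|f\|_{H^{\nu-1}}+\|\mathsf B'\psi\|_{H^{\nu-1/2}}+Z .$$
Here $\mathsf B'$ has order $0$ and is microsupported in an arbitrarily small neighborhood of $\operatorname{supp}\mathsf a$. Iterate with slightly larger cutoffs, from $\nu=n+1$ down to $\nu=\frac32$. We obtain an operator $\mathsf B$ of order $0$, elliptic on $\mathcal S\cap\{z\le z_0/2,\ r\ge r_1\}$, with
$$\|\mathsf B\psi\|_{H^{n+1}}\lesssim \mathsf F+Z .\tag{9}$$

**Step 3: the energy estimate.** We show that
$$X_j^2\lesssim X_{j-1}X_j+\mathcal R\qquad(0\le j\le n).\tag{10}$$
Put $\phi=\partial_t^j\psi$. For a covector $\varpi$ set
$$e(\varpi)=-\mathfrak g(\varpi,d\phi)\,\partial_t\phi+\tfrac12\varpi(\partial_t)\,\mathfrak g(d\phi,d\phi).$$
Let $\Theta(t)$ decrease from $1$ to $0$ near $[\tau,\tau+1]$, with $\Theta'\le-c$ on that interval. Let $\chi(r)$ increase from $0$ to $1$ inside $(r_1,r_2)$. Choose them so that $\Theta,|\Theta'|,\chi,\chi'$ have smooth square roots. The multiplier $\zeta\Theta\chi\,\partial_t$ gives
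$$\begin{aligned}&\iint|\zeta'|\Theta\chi\,e(du)+\zeta|\Theta'|\chi\,e(dt)+\zeta\Theta\chi'\,e(-dr)\\&\qquad=-\iint\zeta\Theta\chi\Big(P\phi\,\partial_t\phi-\tfrac12(\partial_th)(d\phi,d\phi)\Big).\end{aligned}\tag{11}$$
The right side is $O(\mathcal R)$. Indeed, (5) and (7) handle the terms containing $h$. In the term containing $\partial_t^jf$ we integrate by parts $j$ times, which gives $O(\mathsf FZ')$.

We now bound the left side from below. In Minkowski space $e(du)=\frac12|\bar\partial\phi|^2$. So (5) gives
$$e(du)\ge\tfrac14|\bar\partial\phi|^2-C\rho^{-1-3\delta}|\partial\phi|^2 .$$
The error contributes $O(t_1^{-\delta}X_n^2)$, because
$$\langle u\rangle^{-1-\delta}\rho^{-1-3\delta}\lesssim t^{-1-\delta}.\tag{12}$$
For $r\ge R_1-2$ the field $\partial_t$ is uniformly timelike, so $e(dt)\gtrsim|\partial\phi|^2$ there.

It remains to treat $\varpi=dt$ on $r_1<r<R_1$, and $\varpi=-dr$ on $r_1<r<r_2$. On null covectors, the symbol of $e(\varpi)$ as a quadratic form in $\psi$ is $\omega^{2j+1}\mathfrak g(\varpi,\xi)$. This is uniformly positive wherever $\mathsf B$ is not elliptic. It becomes positive everywhere after adding large multiples of the squared symbols of $\mathsf B$ and $P$, normalized to order $2j+2$. For a real cutoff $\beta$ supported in the relevant region, Gårding's inequality and (9) give
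$$c\|\beta\psi\|^2_{H^{j+1}}\le\iint\beta^2e(\varpi)+C\big(\mathsf F^2+Z^2+\|\psi\|^2_{H^j(\text{near }\operatorname{supp}\beta)}\big).$$
We use $\beta^2=\zeta\Theta\chi'$, and $\beta^2=\zeta|\Theta'|\chi$ cut off to $r<R_1$. In both cases the last norm is $O(X_{j-1}^2+Z^2)$.

Thus (11) controls three things:

- all derivatives of order $j+1$ on the time slab, for $r_2\le r\le R_1-1$;
- all derivatives of order $j+1$ on a thin shell inside $(r_1,r_2)$, after letting $\tau\to\infty$;
- in the far region, the slab integral of $|\partial\partial_t^j\psi|^2$ and the weighted integral of $|\bar\partial\partial_t^j\psi|^2$.

We recover the other derivatives in the far region by ellipticity. Where $\partial_t$ is timelike, the spatial part of $\mathfrak g$ is positive definite. For $\beta$ supported there, integrating $\beta^2\mathsf zP\mathsf z$ by parts gives
$$\iint\beta^2|\partial \mathsf z|^2\lesssim\iint\beta^2\big(|\partial_t\mathsf z|^2+|\mathsf z||P\mathsf z|\big)+|\partial\beta|^2\mathsf z^2 .$$
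Each use of this inequality trades one spatial derivative for $\partial_t$.

On a slab take $\mathsf z=\partial^\alpha\psi$ with $|\alpha|=j$. The error is $O(X_{j-1}(X_j+\mathsf F))$. For the weighted integral take $\mathsf z=\bar\partial\partial^\alpha\psi$ with $|\alpha|=j-1$, and let $\beta^2$ be $\langle u\rangle^{-1-\delta}\Theta$ times a radial cutoff. Then
$$|P\mathsf z|\lesssim|f|_j+\rho^{-1+\delta}|\partial\psi|_j,$$
so by (12) the error is $O(X_{j-1}^2+\mathcal R)$. The part $r\le R_1$ of the weighted integral is $O(t_1^{-\delta}X_n^2)$ directly.

Inside the black hole $r$ is a time function. The energy estimate with $r$ as time extends the bound from the thin shell to $r_0\le r\le r_2$. The energy estimate on unit intervals in $t$ then converts slab bounds into bounds at fixed time. This proves (10).

**Step 4: conclusion.** By induction, (10) gives $X_n^2\lesssim\mathcal R$. Apply (4) and (7) to $P_0\psi=f-(P-P_0)\psi$. This gives
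$$Z\le C_{R'}\mathsf F+Ct_1^{-\delta}X_n,\qquad Z'\le C_{R'}(\mathsf F+X_n).$$
For $t_1$ large, independently of $R'$, it follows that $X_n\lesssim_{R'}\mathsf F$. Both assertions now follow from (4) and (7). ∎

### Proof of Proposition 3

Take $\rho_\flat>\rho(R)$ as in Lemma 4, and put $\chi=\chi_\flat(\rho/2\rho_\flat)$. Solve $P^\flat\phi=\chi f$, with data equal to $\chi$ times the data of $\psi$. Then $\psi-\chi\phi$ has data supported in $\rho\le4\rho_\flat$. So does its source, which is $(1-\chi^2)f-[P,\chi]\phi$. Lemmas 4 and 5 give
$$\|\psi\|_{H^k_R}\lesssim\|\psi\|_{\mathcal E^s}+\big\|(v^\delta\mathfrak m+1_{r\le R})^{-1/2}|f|_s\big\|_{L^2}.\tag{13}$$
This implies (a).

For (b), increase $s$ by one and let $\|f\|_{Y^{s+1}}\le1$. Use fixed cutoffs to write $f=f'+f''$, where $f'$ is supported in $\{t\ge t_1,\ r\le R+1\}$ and $f''$ vanishes on $\{t\ge t_1+1,\ r\le R\}$.

By Lemma 5 and (K2), the contribution of $f'$ in $t\ge\tau$ is $O(t_1^{-\delta}+\Lambda^{-2})$. Now fix $t_1$ large. By Rellich's theorem and the extra factor $v^\delta$, the functions $f''$ form a precompact set for the source norm in (13). Their solutions are therefore precompact in $H^k_R$, so their norms on $t\ge\tau$ tend to zero uniformly. ∎

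## 5. An almost conserved covariance

Fix $r_{\mathcal K}>r_0$ so close to $r_0$ that $\{r=r_{\mathcal K}\}$ is spacelike for all $t\ge0$. Advanced solutions with sources in $r>r_{\mathcal K}$ are then supported there.

Choose a partition $1=\chi_{\rm n}(r)+\chi_{\rm f}(r)$, with $\chi_{\rm n}$ supported in $r<R_2$. We take $R_2$ so large that $g$ is close to $\eta$ near the support of $\chi_{\rm f}$.

Let $J_0$ be a real pseudodifferential operator of order $0$ on spacetime, commuting with $\partial_t$ and $\partial_\varphi$. We require its full symbol, modulo $S^{-\infty}$, to be $+i$ near the closed future cone of $g_0$ and $-i$ near the closed past cone. We take its kernel so close to the diagonal that $J_0w$ on $r\ge r_{\mathcal K}$ involves only $r\geq(r_0+r_{\mathcal K})/2$. Define
$$J=\chi_{\rm n}J_0+\chi_{\rm f}K^\ell .$$
Choose $t_0=t_0(\ell)\ge2\ell$ so that for $t\ge t_0-\ell$ the cones of $g$ lie well inside the sets where the symbol of $J_0$ is $\pm i$.

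For a unit cube $C$, let $C^+$ be its enlargement by $\ell/2+1$ in time and by $1$ in space. Norms on $C$ are taken over $r>r_{\mathcal K}$, and norms on $C^+$ over a slightly larger range of $r$ that contains the points seen by $J_0$.

**Lemma 6.** *The following hold in $t\ge t_0$.*

*(a) If $Pw=0$, then for every $s$,*
$$\|PJw\|_{H^s(C)}\lesssim_{s,\ell}\big(\sup_C\mathfrak m_{R_2}\big)\,\|w\|_{H^{-s}(C^+)} .$$
*For cubes in $r>R_2$ this holds in $t\ge\ell$.*

*(b) For a Hadamard state, $\mu-\frac12JE$ is smooth, where $J$ acts in the first variable. Hence $\mu[w,w']-\frac12\sigma_t(w,Jw')$ is given by a smooth kernel in the Cauchy data at time $t$.*

*Proof.* Let $\Pi$ be a translation-invariant operator of order $0$ with kernel near the diagonal. Let its symbol be $1$ for $|\omega|\ge|\xi|/3$ and $0$ for $|\omega|\le|\xi|/4$, modulo $S^{-\infty}$. Near $\operatorname{supp}\chi_{\rm f}$, elliptic regularity shows that $1-\Pi$ is uniformly smoothing on solutions.

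So on solutions we may replace $J$ by $J'=\chi_{\rm n}J_0+\chi_{\rm f}K^\ell\Pi$. This is a pseudodifferential operator whose full symbol is $\pm i$ near the cones of $g$. Hence $[P,J']$ is microsupported where $P$ is elliptic. This proves (a) for cubes that meet $r\le R_2$.

On the other cubes $J=K^\ell$, which commutes with $P_0$. So
$$PJw=\frac1\pi\,\partial_\mu\int\chi_0(t'/\ell)\,\frac{h^{\mu\nu}(t,x)-h^{\mu\nu}(t-t',x)}{t'}\,\partial_\nu w(t-t',x)\,dt' .\tag{14}$$
The kernel is smooth, and it is $O(\mathfrak m)$ with all derivatives. For every $j$ we can write $\Pi=\partial_t^j\Pi_j$ modulo a smoothing operator, with $\Pi_j$ of order $-j$. Integrating by parts $j$ times in $t'$ proves (a).

For (b), the Hadamard condition implies that $(J-i)W$ is smooth. Its imaginary part is $\frac12JE-\mu$. Finally, applying $\sigma_t(\cdot,w')$ to the second variable of $E$ gives $-w'$. ∎

**Lemma 7.** *Fix $\ell$, $s$ and a bounded interval in $[\ell,\infty)$. Suppose that $w$ or $w'$ has data supported in $\rho\ge R$. Then for $t,t'$ in that interval,*
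$$|\sigma_t(w,K^\ell w')-\sigma_{t'}(w,K^\ell w')|\le o(1)\,\|w\|_{-s}\|w'\|_{-s}\qquad(R\to\infty).$$

*Proof.* The time derivative is $-\int w\,PK^\ell w'\,dx$, and the integrand is supported in $\rho\ge R-O(1)$. By duality with the finite-time energy estimate, the $H^{-s}$ norms of $w(t)$ and $w'(t)$ in that region are $O(\|w\|_{-s})$ and $O(\|w'\|_{-s})$. Apply Lemma 6(a), and note that $\mathfrak m\to0$ at infinity. ∎

**Proposition 8.** *(a) Suppose that $g$ extends to $(-\infty,0]\times\mathbb R^3$ with $dt$ timelike, and that $g-\eta\to0$ with all derivatives as $|x|\to\infty$, locally uniformly in $t$. Suppose that for $t\le t_-$ the field $\partial_t$ is timelike and Killing. Then the ground state of the region $t\le t_-$ is Hadamard and is a vacuum at spatial infinity.*

*(b) Both properties persist for a state whose $\mu$ differs by $\sum_j\pm\psi_j\otimes\psi_j$, where the $\psi_j$ are solutions vanishing at infinity and $\sum_j\|\psi_j\|^2_{\mathcal E^s}<\infty$ for all $s$.*

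*Proof.* (a) Ground states are Hadamard [SV]. In the stationary region, the energy $\langle\psi,\psi\rangle_e=\sigma(\partial_t\psi,\psi)$ is comparable to $\int|\partial\psi|^2$, and $D_t$ is self-adjoint for it. By Hardy's inequality, $\sigma(\psi,w)=\langle\psi,\hat w\rangle_e$ for a finite-energy solution $\hat w$ with $\partial_t\hat w=-w$. For $t\le t_--\ell$ we have
$$\mu[w,w']=\tfrac12\langle|D_t|\hat w',\hat w\rangle_e,\qquad \tfrac12\sigma_t(w,K^\ell w')=\tfrac12\langle D_t\mathsf k(\ell D_t)\hat w',\hat w\rangle_e .$$
The two multipliers differ by $O(\ell^{-1}\langle D_t\rangle^{-2s})$.

Elliptic regularity and the energy estimate on $[t_-,0]$ give $\|\psi\|_{\mathcal E^s}\lesssim\|\langle D_t\rangle^s\psi\|_e$. By duality, $\|\langle D_t\rangle^{-s}\hat w\|_e\lesssim\|w\|_{-s}$. The proof of Lemma 7 applies on $[t_--\ell,\ell]$, since it only needs the kernel in (14) to tend to zero at infinity. Thus $\varepsilon_s(\ell)=O(1/\ell)$.

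(b) The added kernel is smooth. Its contribution to $\varepsilon_s(\ell,R)$ tends to zero as $R\to\infty$, by Cauchy–Schwarz and dominated convergence. ∎

Any $g$ as in Definition 1 can be extended so as to be flat for $t\le-1$. So states satisfying the hypotheses of the theorem always exist on $\mathcal M$.

Fix a real $\beta\in C_c^\infty(0,1)$ with $\int\beta^2=1$, and define
$$Q_T(w,w')=\tfrac12\int\beta(t-T)^2\,\sigma_t(w,Jw')\,dt .$$
We write $Q^0_T$ for the same form on Kerr.

## 6. The limit of $Q_T^0$ in the past

**Lemma 9.** *Let $w=-E_0F$, with real $F\in C_c^\infty(\{r>r_{\mathcal K}\})$. Then*
$$\lim_{\ell\to\infty}\ \lim_{T\to-\infty}Q^0_T(w,w)=\mu_U(F,F).$$

*Proof.* The Kruskal extension is globally hyperbolic [GHW]. It has a time-reversing isometry $\iota$, which reverses the Boyer–Lindquist time and angle. Apply (K2) to $\iota^*w$. At times before the support of $F$ we obtain the following.

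- **Far region.** Here $\partial^\alpha(\rho w)=O(\langle v\rangle^{-2})$ and $(\partial_t-\partial_\rho)\partial^\alpha(\rho w)=O(\rho^{-1}\langle v\rangle^{-2})$. At fixed $v$, $\rho w\to w_I$ together with its time derivatives.
- **Bounded $r$.** For bounded $U$, $w$ is smooth in $(U,V,\vartheta)$ up to $V=0$. It vanishes for large positive $U$, by finite propagation speed. For $U\le-1$ it is a function of $(\log|U|,y,\vartheta)$, smooth up to $y=0$, all of whose derivatives are $O((\log2|U|)^{-3})$.

For the last assertion, note that the outgoing Kerr time is $-\kappa^{-1}\log|U|$ and the outgoing angle is $\varphi-\Omega t-\Omega\kappa^{-1}\log|U|$, up to smooth functions of $r$.

*The term containing $\chi_{\rm f}K^\ell$.* Change variables from $\rho$ to $v$. By dominated convergence this term tends to $\iint w_I\,\partial_vK^\ell w_I\,dv\,d\hat x$. As $\ell\to\infty$, this tends to the second term of (3).

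*The term containing $\chi_{\rm n}J_0$.* In the coordinates $(t-T,y,\vartheta)$, with measure $dt\,dy\,d\vartheta$, this term equals $\langle \mathsf Aw,w\rangle$. Here $\mathsf A$ is a compactly supported pseudodifferential operator of order $1$, independent of $T$.

The conormal $\xi_y\,dy$ of the horizon is null. On the horizon, $(r^2+a^2\cos^2\theta)\,g_0^{-1}(dt,dy)=r_+^2+a^2$. So the principal symbol of $\mathsf A$ on this conormal bundle is
$$(r_+^2+a^2)\,\beta^2\,|\xi_y| .$$
Let $\tilde\chi(y)$ be a cutoff equal to $1$ on the support of $\mathsf A$, and put $\mathsf z=\tilde\chi(y)\,w_H(U,\vartheta)$. On the slab $T\le t\le T+1$, as $T\to-\infty$, we claim that
$$\tilde\chi w-\mathsf z\to0,\quad y\mathsf z\to0\quad\text{in }H^1,\qquad \mathsf z,\ \partial_t\mathsf z,\ \partial_\vartheta \mathsf z\to0\quad\text{in }L^2 .\tag{15}$$
Indeed, for bounded $U$ the difference $w-w_H$ is $V$ times a smooth function. For $U\le-1$ it is $y$ times a function with the logarithmic bounds above. So every quantity being integrated in (15) is $O((\log(2+|U|))^{-6})$. Since $|U|\to\infty$ for each $y\ne0$, dominated convergence applies.

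The $\dot H^{1/2}(\mathbb R)$ norm is scale invariant. Therefore
$$\big\||D_y|^{1/2}\mathsf z(t)\big\|=\big\||D_U|^{1/2}\big(\tilde\chi(-UV)w_H\big)\big\|\longrightarrow\big\||D_U|^{1/2}w_H\big\| .\tag{16}$$
The limit holds because the dyadic piece of $w_H$ at $|U|\sim2^j$ has $\dot H^{1/2}$ norm $O(j^{-3})$, which is summable. In particular $\mathsf z$ is bounded in $H^{1/2}$, and by (15) we may replace $w$ by $\mathsf z$.

Let $\mathsf D=(1+D_t^2+D_y^2-\Delta_{S^2})^{1/2}$. The principal symbol of $\mathsf A-(r_+^2+a^2)\beta\mathsf D\beta$ vanishes on the conormal bundle of $y=0$. So this operator is a sum of terms $y\mathsf A_1$, $\mathsf A_0Z$ and $\mathsf A_0$, where $\mathsf A_j$ has order $j$ and $Z$ is $\partial_t$ or a rotation field. By (15), each of these terms contributes $o(1)$.

Finally, $0\le\mathsf D-|D_y|\le(1+D_t^2-\Delta_{S^2})^{1/2}$, so by (15) we may replace $\mathsf D$ by $|D_y|$. Now (16) gives the first term of (3). ∎

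## 7. Proof of parts 1 and 2

Fix a compact set $\mathcal K\subset\{r>r_0\}$. Choose $r_{\mathcal K}$ and $R\ge R_2+5$ so that $\mathcal K\subset\{r_{\mathcal K}<r<R\}$. Let $F,F'$ be real, smooth and supported in $\mathcal K$, with $H^{-k}$ norms at most $1$. Put
$$w=-EF_\tau,\qquad w'=-EF'_\tau,\qquad w^{\rm a}=G_{\rm adv}F_\tau .$$

**Dual estimates.** By (2), Proposition 3 is dual to the following statements, in which $C$ runs over a uniformly locally finite cover by unit cubes:
$$\|w\|^2_{-s}+\sum_{C\subset\{t\ge1\}}\big(\sup_C\mathfrak m_{R_2+2}\big)\|w^{\rm a}\|^2_{H^{-s}(C)}\lesssim1,\tag{17}$$
$$\lim_{\Lambda\to\infty}\limsup_{\tau\to\infty}\sum_{C\subset\{1\le t\le\tau-\Lambda\}}\big(\sup_C\mathfrak m_{R_2+2}\big)\|w\|^2_{H^{-s}(C)}=0 .\tag{18}$$
The same holds for $w'$.

For fixed $F$, the data of $w$ at $t=0$ tend to zero as distributions. Indeed, each solution $\psi$ with compactly supported data lies in $H^k_R$, so $\sigma_0(\psi,w)=\langle\psi,F_\tau\rangle\to0$.

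**Propagation.** Apply (2) with $\psi=Jw'$, and average in $t$. If $T\geq t_0$ and $T+1$ precedes the support of $F_\tau$, we get
$$Q_T(w,w')=\tfrac12\langle F_\tau,JEF'_\tau\rangle+\tfrac12\iint\Big(\int_{-\infty}^{t-T}\beta^2\Big)\,w^{\rm a}\,PJw' .\tag{19}$$
By Lemma 6(a), Cauchy–Schwarz and (17), the last integral is $O_\ell(1)$. Here $w'$ differs from its advanced solution only on a bounded number of the relevant cubes, and finite-time estimates apply on those.

Subtracting two copies of (19) and using (18), we obtain for each $\ell$
$$\lim_{\Lambda\to\infty}\limsup_{\tau\to\infty}\big|Q_{t_0}(w,w')-Q_{\tau-\Lambda}(w,w')\big|=0 .\tag{20}$$

**The initial time.** Split the data of $w$ and $w'$ at $t=0$ with a cutoff at $\rho\sim R'$, where $R'$ is large. By Hardy's inequality and (17), all pieces are bounded in $\|\cdot\|_{-s}$, uniformly in $R'$, $\tau$ and $\ell$.

Consider $\mu[w,w']-Q_{t_0}(w,w')$. By Definition 2 and Lemma 7, the terms containing a far piece contribute at most $C\varepsilon_s(\ell)+o_{R'\to\infty}(1)$.

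The two near pieces agree with $w,w'$ near the black hole. At times near $t_0$ they are therefore supported in a fixed compact subset of $r>r_0$. By Lemma 6(b) they are paired with a smooth kernel. This term is bounded, and for fixed $F,F'$ it tends to zero as $\tau\to\infty$.

Hence, for large $\ell$,
$$|\mu[w,w']-Q_{t_0}(w,w')|\lesssim_\ell1,\qquad \limsup_{\tau\to\infty}|\mu[w,w']-Q_{t_0}(w,w')|\le C\varepsilon_s(\ell),\tag{21}$$
with $C$ independent of $\ell$.

**Part 1.** The time translates of $g$ converge to $g_0$ in $C^\infty_{\rm loc}$. By continuous dependence on the coefficients over finite times, $E(F_\tau,F'_\tau)\to E_0(F,F')$, and for fixed $\Lambda$,
$$Q_{\tau-\Lambda}(w,w)\to Q^0_{-\Lambda}(E_0F,E_0F).$$
Let $\tau\to\infty$, then $\Lambda\to\infty$, then $\ell\to\infty$. By (20), (21) and Lemma 9,
$$\mu(F_\tau,F_\tau)=\mu[w,w]\to\mu_U(F,F).$$
Polarization gives part 1.

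**Part 2.** For each $k$ and a sufficiently large fixed $\ell$, (19) and (21) give
$$\big|(\mu-\tfrac12JE)(F_\tau,F'_\tau)\big|\lesssim\|F\|_{H^{-k}}\|F'\|_{H^{-k}},$$
uniformly for large $\tau$. On translates of $\mathcal K$, the operator $J-J_0$ is uniformly smoothing on solutions, as in Lemma 6. Since $k$ is arbitrary, the translates of $\mu-\frac12J_0E$ are bounded in $C^\infty_{\rm loc}$. In particular $\mu_U-\frac12J_0E_0$ is smooth.

Let $\mathcal H_N$ be the Hadamard parametrix of $g$, truncated at order $N$ and defined near the diagonal. We may take the kernel of $J_0$ as close to the diagonal as we like. The following two facts hold uniformly for the translates of $g$, which form a precompact family of metrics.

- Given $j$, the difference $2\operatorname{Im}\mathcal H_N-E$ is bounded in $C^j$ if $N$ is large. This is the Hadamard expansion of the Green operators [BGP, Chapter 2].
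- $(J_0-i)\mathcal H_N$ is bounded in $C^\infty$. Indeed, in normal coordinates centered at the second point, $\mathcal H_N$ is a combination with smooth coefficients of two fixed Minkowski distributions. Their wave front sets lie in the future cone.

The imaginary part of the second expression is $J_0\operatorname{Im}\mathcal H_N-\operatorname{Re}\mathcal H_N$. Combining these bounds, the translates of $W-\mathcal H_N$ are bounded in any given $C^j$ near the diagonal, for $N$ large. They converge as distributions by part 1. By Arzelà–Ascoli they converge in $C^{j-1}$.

The tensor $\langle T_{\mu\nu}\rangle$ is the diagonal value of a second-order differential operator applied to $W-\mathcal H_N$, plus local curvature terms. The coefficients of that operator and the curvature terms converge along with the metric. This proves part 2. ∎

## 8. Proof of part 3

By part 2 it suffices to compute the flux in the Unruh state on Kerr. We use Boyer–Lindquist coordinates.

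**Modes.** Let $Y_{lm}(\theta,\varphi;a\omega)$ be the spheroidal harmonics, normalized in $L^2(S^2)$, and put $k=\omega-m\Omega$. Separated solutions have the form
$$\mathsf Z=e^{-i\omega t}\,Y_{lm}\,\mathsf R(r),\qquad \mathsf R=(r^2+a^2)^{-1/2}\mathsf X .$$
For real $\omega$ with $\omega k\ne0$, mode stability on the real axis [SR] gives unique solutions with the following asymptotics.

| | $r_*\to-\infty$ | $r_*\to+\infty$ |
|---|---|---|
| $\mathsf X^{\rm in}$ | $Be^{-ikr_*}$ | $e^{-i\omega r_*}+Ae^{i\omega r_*}$ |
| $\mathsf X^{\rm up}$ | $e^{ikr_*}+A'e^{-ikr_*}$ | $B'e^{i\omega r_*}$ |

The greybody factor is $\Gamma=1-|A|^2$. The current $\mathsf j=\Delta\operatorname{Im}(\bar{\mathsf R}\,\partial_r\mathsf R)$ is constant in $r$, and constancy of the Wronskian gives $\omega B'=kB$. Hence
$$\omega\Gamma=k|B|^2,\qquad \mathsf j^{\rm in}=-\omega\Gamma,\qquad \mathsf j^{\rm up}=k\Gamma .\tag{22}$$

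**The mode sum.** Let $F$ be supported in $r>r_+$, and let $w=G_{\rm adv}F$. By the bounds in §6, $w$ is integrable in time at fixed $r$. Green's formula gives
$$\langle F,\mathsf Z\rangle=\Big[\iint\Delta\,(\mathsf Z\,\partial_rw-w\,\partial_r\mathsf Z)\,dt\,d\hat x\Big]^{r\to\infty}_{r\to r_+}.$$
The same bounds justify passing to both limits, and we find
$$|\langle F,\mathsf Z^{\rm in}\rangle|=2|\omega|\,|\hat w_I|,\qquad |\langle F,\mathsf Z^{\rm up}\rangle|=2|k|\,(r_+^2+a^2)^{1/2}|\hat w_H| .$$
The hats denote spheroidal coefficients of Fourier transforms. For $w_I$ the transform is in $v$, at frequency $\omega$. For $w_H$, which is supported in $U<0$, it is in $-\kappa^{-1}\log|U|$, at frequency $k$.

For a function $\mathsf f$ supported in $U<0$, with this transform, one has [B1, Lemma II.6]
$$\big\||D_U|^{1/2}\mathsf f\big\|^2=\frac1{2\pi}\int k\coth(\pi k/\kappa)\,|\hat{\mathsf f}(k)|^2\,dk .$$
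The identity extends to $w_H$ by the dyadic truncation used for (16). So (3) becomes
$$\mu_U(F,F)=\sum_{l,m}\int_{\mathbb R}\frac{d\omega}{8\pi}\left(\frac{|\langle F,\mathsf Z^{\rm in}\rangle|^2}{|\omega|}+\frac{\coth(\pi k/\kappa)}k\,|\langle F,\mathsf Z^{\rm up}\rangle|^2\right).\tag{23}$$

**Renormalization.** The isometry $\iota$ reverses the sign of $E_0$ and exchanges the two cones. Since $\mu_U-\frac12J_0E_0$ is smooth, so is the bisolution
$$\mu_{\rm odd}=\tfrac12(\mu_U-\iota^*\mu_U).$$
The component $T^r{}_t$ is odd under $\iota$, whereas $\operatorname{Re}\mathcal H_N$ and the local curvature terms are even. Also $\mu_U$ is stationary and axisymmetric. So the flux is the integral over $S^2$ of the diagonal of the smooth kernel
$$\mathsf N=-\Delta\,\partial_t\partial_{r'}\mu_{\rm odd}\big|_{r'=r}\qquad\text{on }(\mathbb R\times S^2)^2 .$$

We may compute $\mathsf N$ from (23). Indeed, the cylinder of radius $r$ is non-characteristic. So a smooth, compactly supported single or double layer on it has the form $F_1+P_0F_2$, where $F_1$ is smooth and both terms have compact support in the exterior. Neither $\mu_{\rm odd}$ nor the modes detect $P_0F_2$.

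In (23), the reflection $\iota$ conjugates the radial factor $\mathsf R(r)\bar{\mathsf R}(r')$. Passing to $\mu_{\rm odd}$ and applying $-\Delta\partial_t\partial_{r'}$ at $r'=r$ therefore replaces this factor by $\omega\mathsf j$. By (22), $\mathsf N$ is diagonal in the functions $e^{-i\omega t}Y_{lm}$, with spectral density
$$d_{lm}(\omega)=\frac{\omega\Gamma_{lm}(\omega)}{8\pi}\Big(\coth\frac{\pi k}\kappa-\operatorname{sgn}\omega\Big).$$
Both factors have the sign of $k$, so $d_{lm}\ge0$, including in the superradiant range.

**The trace.** Test $\mathsf N$ on $\gamma_\epsilon(t)e_j(\hat x)$, where $(e_j)$ is an orthonormal basis of spherical harmonics and $\gamma_\epsilon\ge0$ is an approximate identity. Sum over $j$ by monotone convergence. Then let $\epsilon\to0$, using the smoothness of $\mathsf N$, Fatou's lemma and $|\hat\gamma_\epsilon|\le1$. This gives
$$\int_{S^2}\mathsf N\big|_{\rm diag}=\sum_{l,m}\int_{\mathbb R}d_{lm}(\omega)\,d\omega<\infty .$$
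Finally use the symmetry $(\omega,m)\mapsto(-\omega,-m)$ and the identity $\coth x-1=2/(e^{2x}-1)$. The flux equals
$$\frac1{2\pi}\sum_{l,m}\int_0^\infty\frac{\omega\,\Gamma_{lm}(\omega)}{e^{2\pi(\omega-m\Omega)/\kappa}-1}\,d\omega .$$
This completes the proof of the theorem. ∎
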